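# The Balian–Low theorem for Lie groups is an index theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Modulation spaces and coorbit spaces are built from a redundant expansion along the orbit of a group representation. We show that this expansion can be discretized to a well-localized Riesz basis exactly when one integer vanishes. For irreducible representations of connected unimodular Lie groups, and of exponential groups, it never vanishes. This gives a Balian–Low theorem for all these groups, with strict density inequalities in the unimodular case. For the shearlet group of $\mathbb R^d$ the integer is $\pm(1+(-1)^d)$, so localized shearlet bases exist precisely in odd dimensions. We deduce that the usual cone-adapted shearlet systems and curvelet systems in the plane are never Riesz bases.

## 1. Introduction

Beltiţă and Beltiţă [BB] attach modulation spaces to irreducible representations of nilpotent Lie groups by means of an expansion
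$$f=\int\langle f,\pi(x)h\rangle\,\pi(x)h\,dx$$
with a smooth window $h$. The same expansion underlies coorbit theory [FG], and hence Gabor, wavelet and shearlet analysis. Coorbit theory discretizes it to a frame. Can it be discretized to a *basis* without losing localization? For wavelets in $L^2(\mathbb R)$ it can. For the Heisenberg group it cannot, by the Balian–Low theorem. We answer the question in general.

### Previous results

- For Gabor systems on arbitrary point sets, the Balian–Low theorem and strict density inequalities were proved in [AFK]. See [GM] for varying windows.
- Gröchenig, Romero, Rottensteiner and van Velthoven [GRRV] proved them for homogeneous nilpotent groups. The most general result I know is that of Enstad and van Velthoven [EV] (October 2026). It covers all simply connected nilpotent groups and one smooth window. Both proofs use deformations.
- Outside nilpotent groups there are individual results, notably for Bergman spaces of the disc [Se] and for wavelets in the Hardy space [Au].
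- Shearlet Riesz bases exist when the Fourier transform of the generator may be discontinuous [FM]. Houska [Hou] found obstructions to shearlet scaling functions. A compactly supported orthonormal basis with a multiresolution structure and the approximation properties of shearlets is described in [BKZ, §1.1] as a "holy grail" of the subject.

### Definitions

Let $G$ be a Lie group with finitely many components, with left Haar measure and modular function $\Delta$. A *projective representation* of $G$ on $\mathcal H\ne0$ is a unitary representation $\pi$ of a central extension $\tilde G$ of $G$ by $\mathbb T$, with $\pi(z)=z$ for $z\in\mathbb T$. A tilde denotes the preimage in $\tilde G$. We lift points of $G$ arbitrarily, since this only affects phases. "Simply connected" includes "connected".

Fix an open, symmetric, relatively compact neighbourhood $U$ of $e$. For a locally bounded Borel function $\Phi\ge0$ on $G$ put
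$$\Phi^\#(x)=\sup_{u\in U}\Phi(ux),\qquad \|\Phi\|_\#=\|F\mapsto F*\Phi^\#\|_{L^2(G)\to L^2(G)} .$$
Call $\Phi$ an *envelope* if $\|1_{G\setminus K}\Phi\|_\#\to0$ as the compact set $K$ exhausts $G$. Covering a compact set by finitely many right translates of $U$ shows that this notion is independent of $U$, and that $\Phi^\#$ is again an envelope. Each of the following conditions suffices:

1. $\Delta^{-1/2}\Phi^\#\in L^1(G)$. This is the usual amalgam condition of coorbit theory.
2. $G$ is connected semisimple with finite centre, and $\Phi^\#\in L^q$ for some $1\le q<2$. This follows from the Kunze–Stein phenomenon [Cw].

An *analyzing window* is a tuple $h=(h_1,\dots,h_m)$ in $\mathcal H$ such that
$$Vf(x)=(\langle f,\pi(x)h_j\rangle)_{j=1}^m$$
defines an isometry into $L^2(\tilde G)^m$ and each $|Vh_j|$ is an envelope.

A family $f_i=\pi(x_i)g_i$ is *localized* if $|Vg_i|\le\Phi$ for one envelope $\Phi$, and the centres $x_i$ are *relatively separated*: $\sup_x\#\{i:x\in x_iU\}<\infty$. Relative separation is automatic for a Bessel family whose $g_i$ lie in a compact subset of $\mathcal H\setminus\{0\}$. Indeed, any such compact set contains only boundedly many members of a family with a given Bessel bound.

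If $\pi$ is irreducible, call $g\ne0$ a *localized vector* when $|\langle g,\pi(\cdot)g\rangle|$ is an envelope. Then $\|\int F(x)\pi(x)g\,dx\|\lesssim\|F\|_2$. By Schur's lemma, a multiple of $g$ is an analyzing window.

### New results

**Theorem 1 (criterion).** Suppose $G$ has a closed, cocompact, simply connected solvable subgroup $B\neq\{e\}$. Let $\pi$ be a projective representation, possibly reducible, with analyzing window $h$. There is an integer $\operatorname{ind}(\pi,h)$, which is zero if $\dim B$ is odd, such that the following are equivalent.

- (a) $\mathcal H$ has a localized Riesz basis.
- (b) $\operatorname{ind}(\pi,h)=0$.
- (c) $\mathcal H$ has localized Riesz bases $(\pi(x_i)g_i)$ with Riesz bounds arbitrarily close to $1$, in which the $g_i$ take finitely many values, each of the form $\sum_j\int\phi_j(x)\pi(x)h_j\,dx$ with $\phi_j\in C_c^\infty(\tilde G)$.

Every noncompact connected linear Lie group has such a subgroup $B$ (see §4.2).

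**Theorem 2 (Balian–Low).** Let $G$ be a connected noncompact Lie group that is unimodular or exponential. An irreducible projective representation of $G$ with an analyzing window has no localized Riesz basis. In particular, if $g$ is a localized vector, then $\pi(\Lambda)g$ is not a Riesz basis for any $\Lambda\subset G$.

Some hypothesis on $G$ is needed. The group $\mathbb C\rtimes\mathbb C^*$ acts irreducibly on $L^2(\mathbb R^2)$ and has $\dim B=3$, so Theorem 1 gives it localized bases.

For a square-integrable representation of a nilpotent group modulo its centre, smooth vectors have Schwartz coefficients. So the expansions of [BB] cannot be made nonredundant in that case, even if the window varies over a bounded set of smooth vectors.

Theorem 2 also shows that no standard weighted Bergman space of an irreducible bounded symmetric domain has a Riesz basis of normalized reproducing kernels. Indeed, in Cartan coordinates the coefficient of the constant function has modulus $\Phi=\prod_j(\cosh t_j)^{-\nu}$. Here $\Phi^\#\lesssim\Phi$, and $\Phi\in L^q$ is an open condition on $q$ that holds at $q=2$.

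For the next statement, identify $\Lambda$ with its counting measure. Its *hull* is the vague closure of its left translates. A $G$-invariant probability measure on the hull has *intensity* $I$ if its mean is $I$ times Haar measure.

**Theorem 3 (strict density).** Let $G$ be connected, noncompact and unimodular. Let $\pi$ be irreducible with formal degree $d_\pi$, and let $g$ be a localized vector. If $\pi(\Lambda)g$ is a frame (respectively a Riesz sequence), then every invariant probability measure on the hull has intensity $>d_\pi$ (respectively $<d_\pi$). In particular:

- if $G$ is amenable, the Beurling densities satisfy $D^-(\Lambda)>d_\pi$ (respectively $D^+(\Lambda)<d_\pi$);
- if $\Lambda$ is a lattice, then $\operatorname{vol}(G/\Lambda)\,d_\pi<1$ (respectively $>1$).

The nilpotent case contains the main theorem of [EV].

Now let $\pi(t,M)f=|\det M|^{-1/2}f(M^{-1}(\cdot-t))$ on $L^2(\mathbb R^d)$.

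**Theorem 4 (dilation groups).** Let $H\subset GL_d(\mathbb R)$ be closed with finitely many components. Suppose its identity component $H_0$ is simply connected and solvable, and $H_0^T$ has free open orbits $\Omega_1,\dots,\Omega_q$ with conull union. Let $X_1,\dots,X_d$ be a basis of $\mathfrak h$ and let $\xi_j\in\Omega_j$. Then for $G=\mathbb R^d\rtimes H$ and every analyzing window,
$$\operatorname{ind}(\pi,h)=\pm\sum_{j=1}^q\operatorname{sgn}\det(X_1^T\xi_j,\dots,X_d^T\xi_j).$$
In particular, for the shearlet group
$$H=\left\{\pm\begin{pmatrix}a^2&s\\0&aI_{d-1}\end{pmatrix}:a>0,\ s\in\mathbb R^{d-1}\right\},$$
a localized Riesz basis of $L^2(\mathbb R^d)$ exists if and only if $d$ is odd. For odd $d$ there is one with finitely many generators, all in $C_c^\infty(\mathbb R^d)$.

The planar systems used in practice are not group orbits, so we define them separately. Fix $r>1$ and put
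$$\psi_{j,k,m}(x)=r^{3j/2}\psi\big((r^{2j}x_1+kr^jx_2,\ r^jx_2)-m\big).$$
Call $\psi$ a *regular generator* if $\hat\psi$ is continuous and, for some $\alpha>1/2$ and $\gamma>1$,
$$|\hat\psi(\xi)|\le C\min(1,|\xi_1|)^\alpha\,w(\xi),\qquad w(\xi)=(1+|\xi_1|)^{-\gamma}(1+|\xi_2|)^{-\gamma}. \tag{1}$$

- A *full shearlet system* consists of the $\psi_{j,k,m}$ with $j,k\in\mathbb Z$, $m$ in a lattice, and $\psi$ in a finite set of regular generators.
- A *cone-adapted shearlet system* has three parts. The first is the portion $j\ge0$, $|k|\le k_j$ of a full system, where $k_j\to\infty$ and $k_j=O(r^j)$. The second is another such portion with the two variables interchanged. The third consists of the lattice translates of finitely many $\phi\in L^2$.
- A *curvelet system* consists of functions with Fourier support in a fixed ball, together with functions $\pi(t_i,R_{\theta_i}A_{a_i})g_i$. Here $R_\theta$ is a rotation, $A_a=\operatorname{diag}(a^2,a)$, $0<a_i\le1$, and the $\hat g_i$ lie in a bounded subset of $C_c^\infty(\{\xi_1\ne0\})$. The parameters are otherwise arbitrary.

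These classes contain the compactly supported, optimally sparse shearlets of [KL], for which $\alpha>5$ and $\gamma\ge4$, and the curvelets of [CD].

**Theorem 5.** No full shearlet system, cone-adapted shearlet system or curvelet system is a Riesz basis of $L^2(\mathbb R^2)$.

The existence statement in Theorem 1 is nonconstructive, and I do not claim that those bases can be made orthonormal. Theorem 5 does not exclude anisotropic bases of other kinds.

**Sources of ideas.** The splitting into half-spaces in §3.3 adapts the obstruction to Wannier bases of Ludewig and Thiang [LT], who assume polynomial growth; see also [KM]. Paradoxical nets (§3.4) are familiar from [Wh]. In §4.2, Step 2 recovers part of Anh's structure theory [An], and Step 4 is an argument of Lafforgue [La, §2]. Section 5 uses the averaging identity of [BCHL] in the dynamical setting of [ER].

## 2. Quoted results

Write $\mathcal K$ for the compact operators. A C\*-algebra is *elementary* if it is isomorphic to the compact operators on some nonzero Hilbert space. A projection $p$ in an algebra $A$ is *minimal* if $pAp=\mathbb Cp\neq0$.

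Let $\mathcal L_G=\{F\in L^2(\tilde G):F(xz)=\bar zF(x)\text{ for }z\in\mathbb T\}$, with
$$\mathsf L_xF=F(x^{-1}\cdot),\qquad \mathsf R_yF=\Delta(y)^{1/2}F(\cdot\,y).$$
Let $A_G$ be the norm closure of $\{\mathsf R(k):k\in C_c(\tilde G)\}$. It is a reduced twisted group algebra $C_r^*(G,\sigma)$ and a direct summand of $C_r^*(\tilde G)$. Its weak closure is the commutant of $\mathsf L$. All crossed products below are reduced.

**(T) Thom isomorphism** [Co, PR]. Let $B$ be simply connected and solvable, of dimension $n$. For every $B$-C\*-algebra $D$ there is an isomorphism $\theta_D:K_i(D\rtimes_\sigma B)\to K_{i+n}(D)$, natural in $D$. If $D$ is separable and $K_*(D)=0$, then every twisted crossed product of $D$ by $B$ has zero K-theory. (Remove the twist by tensoring with $\mathcal K$, and iterate Connes' theorem.)

**(C) Cuntz** [Cu], [Rø, §4.1]. Two full, properly infinite projections of a C\*-algebra with the same $K_0$-class are Murray–von Neumann equivalent.

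**(P) Plancherel trace.** The reduced C\*-algebra of a unimodular group has a faithful, densely defined, lower semicontinuous trace. It induces a homomorphism $K_0\to\mathbb R$ that is positive on every nonzero projection of the stabilization.

**(G) Green** [Gr1, Gr2].

1. For $B\subset G$ closed, $C_0(B\backslash G)\rtimes_\sigma G\cong A_B\otimes\mathcal K(L^2(B\backslash G))$. A Borel transversal implements the isomorphism.
2. Let $B$ be simply connected and solvable, and let $N$ be a connected normal subgroup with $\tilde N$ abelian. Then $A_N=C_0(X)$, where $X=\{x\in\tilde{\mathfrak n}^*:x(Z)=1\}$ is an affine space of characters of $\tilde N$ and $Z$ is a suitably normalized generator of $\operatorname{Lie}\mathbb T$. The algebra $A_B$ is a twisted crossed product of $C_0(X)$ by $B/N$. If the orbit $\Omega$ of $x$ is open, with stabilizer $B_1$, then the ideal $A_\Omega$ over $\Omega$ is Morita equivalent to $A_{B_1/N}$, formed with the extension $\tilde B_1/\ker x$.

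**(D) Dirac induction.** Let $G$ be a connected Lie group with maximal compact subgroup $K$. Assume that the isotropy representation is spin, which can be arranged by passing to a cover of degree at most two.

1. Sending a representation $\kappa$ of $K$ to the equivariant index of the $\kappa$-twisted Dirac operator on $G/K$ gives an isomorphism $\mathrm{DI}:R(K)\to K_{\dim G/K}(C_r^*G)$. The other K-group vanishes [CEN]. The inverse is Kasparov's dual Dirac map [Ka].
2. If $G$ is unimodular and $\dim G/K$ is even, the Plancherel trace of $\mathrm{DI}(\kappa)$ is a fixed multiple of the top-degree part of $\hat A\wedge\operatorname{ch}(\kappa)$. These are the Chern–Weil forms of an invariant connection on $G\to G/K$ [CM, Wa].

## 3. Proof of Theorem 1

### 3.1 The index

The projection $P=VV^*$ is right convolution by the matrix with columns $Vh_j$. These columns are dominated by an envelope, so cutting them off far away changes $P$ by an operator of small norm. Hence $P\in A_G\otimes M_m$.

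Choose a relatively compact Borel transversal $Y$ with $\tilde G=\tilde BY$. Haar measure becomes the product of Haar measure on $\tilde B$ and a finite measure on $Y$. Thus $\mathcal L_G=\mathcal L_B\otimes L^2(Y)$, and $\mathsf L_b$ acts as $\mathsf L_b\otimes1$.

For $k\in C_c(\tilde G)$, the operator $\mathsf R(k)$ becomes a right convolution on $\tilde B$. Its kernel is continuous and compactly supported, with values in the Hilbert–Schmidt operators on $L^2(Y)$. Therefore
$$A_G\subset A_B\otimes\mathcal K(L^2(Y)). \tag{2}$$
Put $E=L^2(Y)^m\oplus\ell^2$ and regard $V$ as a map into $\mathcal L_B\otimes E$. Then $P\in A_B\otimes\mathcal K(E)$. With $n=\dim B$, define
$$\operatorname{ind}(\pi,h)=\theta_{\mathbb C}[P]\in K_n(\mathbb C).$$
This group is $\mathbb Z$ for even $n$ and $0$ for odd $n$. The index vanishes exactly when $[P]=0$ in $K_0(A_B)$.

### 3.2 Localized families as operators

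**Lemma 6.** Suppose each point of $G$ lies in at most $N$ of the sets $x_iU$, and $|F_i|\le\Phi$. Then
$$\Big\|\sum c_i\mathsf L_{x_i}F_i\Big\|_2\le(N/|U|)^{1/2}\,\|\Phi\|_\#\,\|c\|_2 .$$
In particular, envelopes are square integrable.

*Proof.* For $y\in x_iU$ we have $\Phi(x_i^{-1}x)\le\Phi^\#(y^{-1}x)$. So the sum is bounded pointwise by $|U|^{-1}(\sum|c_i|1_{x_iU})*\Phi^\#$. Finally, $\|\sum|c_i|1_{x_iU}\|_2^2\le N|U|\|c\|_2^2$. ∎

Let $D$ be the C\*-algebra of bounded functions $a$ on $B$ for which $y\mapsto a(\cdot\,y)$ is norm continuous. Let $\mathcal A$ be the closed span of the operators $a\,\mathsf R(k)\otimes S$ on $\mathcal L_B\otimes E$, where $a\in D$, $k\in C_c(\tilde B)$ and $S\in\mathcal K(E)$.

Multiplication and $\mathsf R$ form the regular representation of $D\rtimes_\sigma B$ induced from evaluation at $e$. Conjugation by $\mathsf L_b$ identifies it with the one induced from evaluation at any $b$. So it is faithful, and
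$$\mathcal A=(D\rtimes_\sigma B)\otimes\mathcal K(E).$$

Fix a relatively separated family $(b_i)_{i\in I}$ in $B$. Call $T:\ell^2(I)\to\mathcal L_B\otimes E$ *basic* if $T\delta_i=\mathsf L_{b_i}\phi_i$, where the $\phi_i$ have a common compact support and form a precompact set. Bounded overlap gives
$$\|T\|\le C\sup_i\|\phi_i\|, \tag{3}$$
where $C$ depends only on that support and on $(b_i)$. Let $\mathcal E$ be the norm closure of the basic operators.

**Lemma 7.**

1. $\mathcal A\mathcal E\subset\mathcal E$ and $\mathcal E\mathcal E^*\subset\mathcal A$.
2. $\mathcal E$ contains a basic isometry $W$.
3. Let $(\pi(x_i)g_i)$ be localized, with synthesis operator $S$. Write $x_i=b_iy_i$ with $y_i\in Y$. Then $VS$ belongs to the space $\mathcal E$ of the family $(b_i)$.

*Proof.* (1) We have $a\mathsf R(k)\mathsf L_{b_i}=\mathsf L_{b_i}\,a(b_i\cdot)\,\mathsf R(k)$. The functions $a(b_i\cdot)$ are bounded and equicontinuous. By Arzelà–Ascoli, the generators of $\mathcal A$ map basic operators to basic operators.

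By (3), $\mathcal E$ is the closed span of the operators $T\delta_i=1_J(i)\,\mathsf L_{b_i}\phi\otimes v$, where $J\subset I$, $v\in E$, and $\phi\in\mathcal L_B$ is continuous with compact support. For two such operators,
$$TT'^*=\int_{\tilde B}a_y\mathsf R_y\,dy\otimes\langle\cdot,v'\rangle v,\qquad a_y(x)=\Delta_B(y)^{-1/2}\sum_{i\in J\cap J'}\phi(b_i^{-1}x)\overline{\phi'(b_i^{-1}xy)}. \tag{4}$$
By bounded overlap, $y\mapsto a_y$ lies in $C_c(\tilde B,D)$. Hence $TT'^*\in\mathcal A$.

(2) Take such a $\phi$ of norm one. Split $I$ into finitely many classes $I_l$, within each of which the sets $b_i\operatorname{supp}\phi$ are disjoint. Choose orthonormal $v_l\in E$ and put $W\delta_i=\mathsf L_{b_i}\phi\otimes v_l$ for $i\in I_l$.

(3) By Lemma 6, $VS$ is the norm limit of the operators $\delta_i\mapsto\mathsf L_{b_i}\mathsf L_{y_i}(1_KVg_i)$ as $K$ exhausts $G$. These are basic, because the $g_i$ are bounded, $1_KV$ is Hilbert–Schmidt, and $Y$ is relatively compact. ∎

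Put $Q=WW^*\in\mathcal A$.

### 3.3 (a) implies (b)

Let $S$ be the synthesis operator of a localized Riesz basis. The operator $VSW^*\in\mathcal A$ vanishes on $\ker Q$ and maps $\operatorname{ran}Q$ bijectively onto $\operatorname{ran}P$. Polar decomposition gives $P\sim Q$ in $\mathcal A$.

Define
$$\chi=(\mathrm{ev}_e)_*\circ\theta_D:K_0(\mathcal A)\to K_n(\mathbb C).$$
Naturality of $\theta$ for the inclusion $\mathbb C\subset D$ gives $\operatorname{ind}(\pi,h)=\chi[P]=\chi[Q]$.

Choose a surjective homomorphism $t:B\to\mathbb R$. Let $D_\pm\subset D$ be the invariant ideal of functions that tend to zero uniformly as $t\to\mp\infty$. Splitting $I$ according to whether $t(b_i)\ge0$ gives an orthogonal decomposition $Q=Q_++Q_-$. By (4), $Q_\pm\in(D_\pm\rtimes_\sigma B)\otimes\mathcal K(E)$.

Choose $X\in\mathfrak b$ with $t(\exp sX)=s$. The evaluations at $\exp(\mp sX)$, $0\le s\le\infty$, form a homotopy from $\mathrm{ev}_e|_{D_\pm}$ to zero. Naturality for $D_\pm\subset D$ now gives $\chi[Q_\pm]=0$. So the index vanishes.

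### 3.4 (b) implies (c)

Suppose $[P]=0$ in $K_0(A_B)$, and hence in $K_0(\mathcal A)$. By (P), $B$ is not unimodular.

**A net with $Q\precsim P$.** Let $F$ be a nonzero $Vh_j$, normalized to have norm one. Choose a compact $K_0\supset U$ with
$$|U|^{-1/2}\big\|1_{G\setminus K_0}|F|\big\|_\#<1/4.$$
Let $\Gamma\subset B$ be maximal such that the sets $\gamma K_0$ are disjoint. Then $\Gamma K_1=B$ for $K_1=K_0K_0^{-1}\cap B$. Form $\mathcal E$, $W$ and $Q$ for the family $\Gamma$.

The operator $T\delta_\gamma=\mathsf L_\gamma F$ lies in $\mathcal E$ and satisfies $PT=T$. Split $F$ into its parts on and off $K_0$. Lemma 6 gives $\|Tc\|\ge(\frac34-\frac14)\|c\|$. Polar decomposition of $TW^*$ yields $Q\precsim P$.

**$Q$ is full.** The closed ideal generated by $Q$ contains $\mathcal E\mathcal E^*$, because $TT'^*=(TW^*)Q(WT'^*)$. Take $0\le\eta\in C_c(B)$ with $\eta\ge1$ on $K_1$. Then $a=\sum_\gamma\eta(\gamma^{-1}\cdot)$ is invertible in $D$. For $k\in C_c(\tilde B)$ and $S\in\mathcal K(E)$,
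$$a\mathsf R(k)\otimes S=\sum_\gamma\mathsf L_\gamma\,(\eta\mathsf R(k)\otimes S)\,\mathsf L_\gamma^* .$$
The operator in brackets is compact and has a compactly supported kernel. Approximate it by finite-rank operators with kernels in a fixed compact set. By bounded overlap the corresponding sums converge in norm, so the left side lies in the closed span of $\mathcal E\mathcal E^*$. Elements of $D$ are multipliers of $\mathcal A$ and $a$ is invertible. Hence the ideal is all of $\mathcal A$.

**$Q\sim Q\oplus Q$.** Put $U_0=U\cap B$. Measuring in $B$, choose $y\in B$ with $\Delta_B(y)|U_0|\ge2|K_1|$. For finite $\Sigma\subset\Gamma$, the set $\Sigma U_0y$ has measure $\Delta_B(y)|U_0|\,\#\Sigma$. It is covered by the sets $\gamma K_1$ with $\gamma\in\Gamma\cap\Sigma U_0yK_1^{-1}$. Therefore
$$\#(\Gamma\cap\Sigma U_0yK_1^{-1})\ge2\,\#\Sigma .$$
Hall's marriage theorem gives an injection $\beta:\Gamma\times\{1,2\}\to\Gamma$ with all $\gamma^{-1}\beta(\gamma,l)$ in one compact set. The Schröder–Bernstein construction, applied together with $\gamma\mapsto(\gamma,1)$, makes $\beta$ bijective and preserves this property.

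The isometries $W_l\delta_\gamma=W\delta_{\beta(\gamma,l)}$ are basic. So $W_1W^*$ and $W_2W^*$ are partial isometries in $\mathcal A$. Both have initial projection $Q$, and their range projections are orthogonal with sum $Q$. Thus $Q$ is properly infinite and $[Q]=0$.

**Conclusion.** Since $Q$ is full, $P\oplus P\precsim Q^{\oplus N}\precsim Q\precsim P$ for some $N$. So $P$ is also full and properly infinite. By (C), there is $u\in\mathcal A$ with $u^*u=Q$ and $uu^*=P$. Then $uW\in\mathcal E$, and $V^*uW:\ell^2(\Gamma)\to\mathcal H$ is unitary.

Let $0<\varepsilon<1$. By (3), $uW$ is within $\varepsilon$ of a basic operator $T\delta_\gamma=\mathsf L_\gamma\phi_\gamma$ in which the $\phi_\gamma$ take finitely many values, with smooth $\mathcal L_G^m$-components. Then $V^*T$ is within $\varepsilon$ of a unitary. Hence
$$V^*T\delta_\gamma=\pi(\gamma)V^*\phi_\gamma,\qquad\gamma\in\Gamma,$$
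is a Riesz basis with bounds $(1\pm\varepsilon)^2$. Its windows $V^*\phi_\gamma$ have the form required in (c).

Finally, let $\Phi=\sum_j|Vh_j|$. For each of the finitely many $\phi$,
$$|VV^*\phi|(x)\le C\sup_{y\in\operatorname{supp}\phi}\Phi(y^{-1}x),$$
so the basis is localized. Since (c) trivially implies (a), Theorem 1 is proved. ∎

## 4. Proof of Theorem 2

By Theorem 1 it suffices to show that the index is nonzero. By Schur's lemma, $P$ is minimal in $A_G\otimes M_m$. So it generates an ideal $J\otimes M_m$ with $J$ elementary, and $[P]$ generates $K_0(J)\cong\mathbb Z$.

### 4.1 Exponential groups

Here $B=G$, and the next proposition shows that the index is $\pm1$.

**Proposition 8.** If $B$ is exponential and $J\subset A_B$ is an elementary ideal, then $K_*(A_B/J)=0$.

*Proof.* We use induction on $\dim B$, the case of dimension zero being trivial. Let $\mathfrak n$ be a minimal ideal of $\mathfrak b$. It is abelian, of dimension $k\in\{1,2\}$.

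Its preimage $\tilde{\mathfrak n}$ is abelian too. Otherwise $k=2$ and $B$ preserves an area form on $\mathfrak n$. The nonreal weights on $\mathfrak n$ would then be purely imaginary, which is impossible for an exponential group. So we may use the notation of (G2).

For $x\in X$ let $\rho_x=\operatorname{Ind}_{\tilde N}^{\tilde B}x$, and put $\Omega=\{x:\rho_x(J)\ne0\}$. The $\rho_x$ form a faithful family, so $\Omega$ is nonempty. It is invariant. It is open, because the $\rho_x$ can be realized on $L^2(B/N)$ and then depend strongly continuously on $x$.

Let $\rho$ be the unique irreducible representation of $A_B$ that is nonzero on $J$. For $x\in\Omega$, it is a subrepresentation of $\rho_x$. So the spectral measure of $\rho|_{\tilde N}$ is carried by the orbit of $x$. Hence $\Omega$ is a single open orbit and $\rho(A_\Omega)\ne0$. As $\rho$ is irreducible and $J$ is simple, $J\subset A_\Omega$.

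Stabilizers in modules of exponential type are connected [Be, Ch. I]. So $B_1/N$ is exponential, and $\Omega\cong B/B_1\cong\mathbb R^k$. An open embedding $\mathbb R^k\to\mathbb R^k$ has degree $\pm1$, so $K_*(C_0(X\setminus\Omega))=0$. By (T), $K_*(A_B/A_\Omega)=0$. By (G2) and induction, $K_*(A_\Omega/J)=0$. The six-term sequence finishes the proof. ∎

### 4.2 Unimodular groups

**Lemma 9.** Let $R$ be simply connected and solvable. If the coadjoint action on $\{\xi\in\tilde{\mathfrak r}^*:\xi(Z)=1\}$ is transitive, then $A_R$ is elementary.

*Proof.* We use induction on $\dim R$. Take a minimal ideal $\mathfrak n$ and a point $x$ of $X=\{x\in\tilde{\mathfrak n}^*:x(Z)=1\}$. The group $R$ is transitive on the affine space $X$, so the stabilizer $R_1$ is connected. Also, $R_1$ is transitive on the extensions of $x$ to $\tilde{\mathfrak r}$, and hence on its extensions to $\tilde{\mathfrak n}+\tilde{\mathfrak r}_1$.

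If $\tilde{\mathfrak n}$ is abelian, then $A_R$ is Morita equivalent to $A_{R_1/N}$ by (G2). The transitivity just noted is the hypothesis of the lemma for $R_1/N$.

Otherwise $\tilde{\mathfrak n}$ is a Heisenberg algebra. Then $N$ is simply transitive on $X$, so $R=N\rtimes R_1$. By the Stone–von Neumann theorem, $A_N\cong\mathcal K$. The simply connected group $R_1$ acts linearly and symplectically on $\ker x$, so the metaplectic representation implements its action on $A_N$. Thus $A_R\cong\mathcal K\otimes A_{R_1}$, and $R_1$ satisfies the hypothesis of the lemma. ∎

Now let $G$ be connected, noncompact and unimodular.

**Step 1: reduction to a linear group.** The projective kernel of $\pi$ is compact, because a nonzero function $|Vh_j|\in L^2(G)$ is invariant under it. Divide by it. Envelopes descend after taking suprema over its cosets, so localized families remain localized.

We may thus assume that $\pi$ is faithful on $\tilde G$. By Schur's lemma the centre of $\tilde G$ is $\mathbb T$. So the adjoint action on $\tilde{\mathfrak g}$ is a faithful representation of $G$.

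By [Ho, Ch. XVIII], a connected Lie group with a faithful finite-dimensional representation has the form $G=R\rtimes M$. Here $R$ is simply connected and solvable, and $M$ is an almost direct product of a torus and a semisimple group with finite centre. Write the Iwasawa decomposition as $M=B_0K$, with $B_0$ simply connected and solvable. We take $B=R\rtimes B_0$.

**Step 2: $A_R$ is elementary.** By complete reducibility, $\tilde{\mathfrak r}=\mathbb RZ\oplus\mathfrak v$ with $\mathfrak v$ invariant under $M$. Choose a $K$-invariant decomposition $\tilde{\mathfrak m}=\tilde{\mathfrak k}\oplus\mathfrak p$. The complement $\mathfrak p\oplus\mathfrak v$ defines an invariant connection on $\tilde G\to\tilde G/\tilde K$, with curvature $\Theta(X,X')=-[X,X']_{\tilde{\mathfrak k}}$. We have
$$\Theta(\mathfrak v,\mathfrak p)=0,\qquad \Theta|_{\mathfrak v\times\mathfrak v}=-\omega Z,$$
where $\omega$ is the $Z$-component of the bracket on $\mathfrak v$.

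Suppose $0\ne X\in\ker\omega$. Then contraction with $X$ kills $\Theta$, so every Chern–Weil form of top degree vanishes. Apply (D) to $\tilde G$, or to a double cover. It follows that the Plancherel trace vanishes on $K_0$. This contradicts (P), since $A_G$ is a direct summand of the reduced algebra of that group and $P\ne0$. So $\omega$ is nondegenerate.

For any $\xi\in\tilde{\mathfrak r}^*$ with $\xi(Z)=1$, the form $\omega_\xi=\xi([\cdot,\cdot])$ on $\mathfrak r\cong\mathfrak v$ is cohomologous to $\omega$. The group $R$ is unimodular, being closed and normal in $G$. So exact top-degree forms on $\mathfrak r$ vanish, and $\omega_\xi$ has the same top exterior power as $\omega$. Thus every $\omega_\xi$ is nondegenerate, and every orbit in the hyperplane $\xi(Z)=1$ is open. The hyperplane is connected, so Lemma 9 applies.

**Step 3: reduction to a reductive group.** Identify $Y$ with $B\backslash G=B_0\backslash M$. Under (G1), the inclusion (2) is the natural map $A_G\to C(Y)\rtimes_\sigma G$.

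The group $R$ acts trivially on $Y$. The action of $M$ on the elementary algebra $A_R$ is implemented by a projective unitary representation. So there are a multiplier $\sigma'$ of $M$ and compatible isomorphisms
$$A_G\cong A_R\otimes C_r^*(M,\sigma'),\qquad C(Y)\rtimes_\sigma G\cong A_R\otimes(C(Y)\rtimes_{\sigma'}M).$$

Let $M'$ be the central extension of $M$ defined by $\sigma'$, replaced by a double cover if (D) requires it. It is connected and reductive with compact centre. The group $B_0$ lifts to a closed cocompact subgroup of $M'$. The twisted algebras of $M$ above are direct summands of the corresponding untwisted algebras of $M'$. Hence $[P]$ corresponds to the class of a minimal projection $p\in C_r^*(M')$.

If the index were zero, $[p]$ would vanish in $K_0(C(Y)\rtimes M')$. It would then be killed by the restriction map
$$\operatorname{res}:K_0(C_r^*M')\to K_0(C(B_0\backslash M')\rtimes M')=K_0(C^*B_0),$$
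which factors through that group. So it suffices to prove $\operatorname{res}[p]\ne0$.

**Step 4: the reductive case.** Let $K'$ be the preimage of $K$ in $M'$, and let $\tau$ be the irreducible representation for which $\tau(p)$ has rank one. Under right translation, $pL^2(M')\cong\tau^*$. By Harish-Chandra's admissibility theorem [HC], $\tau$ has finite $K'$-multiplicities. So it maps $C_r^*M'$ into the compact operators and induces $\tau_*:K_0(C_r^*M')\to\mathbb Z$, with $\tau_*[p]=1$. In particular, $\dim M'/K'$ is even by (D1).

Let $\mathbb S$ be the graded spin module. For an irreducible representation $\kappa$ of $K'$, let $m_\kappa$ be the graded dimension of the finite-dimensional space
$$F_\kappa=(\tau^*\otimes\mathbb S\otimes\kappa)^{K'}=p\,(L^2(M')\otimes\mathbb S\otimes\kappa)^{K'}.$$
Write $[p]=\sum_\kappa n_\kappa\mathrm{DI}(\kappa)$.

The number $\tau_*\mathrm{DI}(\kappa)$ is the index of the Dirac operator on the multiplicity space $F_\kappa$. The dual Dirac map computes $n_\kappa$, up to a sign independent of $\kappa$, as the index of radial Clifford multiplication compressed to $F_\kappa$ (see [La, §2]). Both are odd operators on a finite-dimensional graded space, so both have index $m_\kappa$. Hence
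$$1=\tau_*[p]=\pm\sum_\kappa m_\kappa^2 .$$
Therefore $[p]=\pm\mathrm{DI}(\kappa)$ for a single irreducible $\kappa$.

The map $\operatorname{res}$ sends the $M'$-equivariant index of a Dirac operator to its $B_0$-equivariant index. Since $B_0$ is simply transitive on $M'/K'$, the bundle defined by $\kappa$ is $B_0$-equivariantly trivial. So
$$\operatorname{res}[p]=\pm\dim\kappa\cdot\mathrm{DI}_{B_0}(1).$$
This is nonzero by (D1) for $B_0$. Theorem 2 is proved. ∎

## 5. Proof of Theorem 3

Normalize $\|g\|=1$, and put $g_x=\pi(x)g$ and $\Phi(x)=|\langle g,g_x\rangle|$. The set $\Lambda$ is relatively separated. So its hull is compact and consists of uniformly relatively separated families $\mu$, possibly with multiplicities. Let $T_\mu$ be the synthesis operator of $(g_\lambda)_{\lambda\in\mu}$ and let $S_\mu=T_\mu T_\mu^*$. These operators are uniformly bounded by Lemma 6.

The map $\mu\mapsto S_\mu$ is strongly continuous. It suffices to test on $f=g_y$. A compactly supported continuous cutoff of $S_\mu f=\int\langle f,g_x\rangle g_x\,d\mu(x)$ is norm continuous in $\mu$. If the cutoff equals one on $K$, the square of the error is at most
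$$C\int_{G\setminus K}\Phi(x^{-1}y)^2\,d\mu(x)\le C'\int_{(G\setminus K)U}\Phi^\#(z^{-1}y)^2\,dz .$$
This tends to zero uniformly in $\mu$, since $\Phi^\#\in L^2$ and $G$ is unimodular.

Under either hypothesis, the spectrum of $S_\Lambda$ lies in $\{0\}\cup[a,b]$ with $a>0$. Continuous functional calculus preserves bounded strong limits, so the same holds for every $S_\mu$. For the same reason, the pseudoinverse $S_\mu^+$ and the range projection $\Pi_\mu$ depend strongly continuously on $\mu$. The functions
$$u(\mu,x)=\|\Pi_\mu g_x\|^2,\qquad v(\mu,x)=\langle S_\mu^+g_x,g_x\rangle$$
are therefore continuous and invariant under simultaneous translation. They have the following properties.

- $u\le1$, and $T_\mu$ is onto if and only if $u(\mu,\cdot)\equiv1$.
- For $\lambda\in\mu$, the numbers $v(\mu,\lambda)$ are the diagonal entries of the projection $T_\mu^*S_\mu^+T_\mu$. So they are at most $1$, and $T_\mu$ is injective if and only if they all equal $1$.

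Put $m(\mu,x,\lambda)=d_\pi|\langle(S_\mu^+)^{1/2}g_\lambda,g_x\rangle|^2$. The orthogonality relations give $\int m\,dx=v(\mu,\lambda)$, and the definition of $S_\mu$ gives $\int m\,d\mu(\lambda)=d_\pi u(\mu,x)$.

Fix an invariant probability measure on the hull, with expectation $\mathbb E$ and intensity $I$. The measure $\mathbb E[m\,dx\,d\mu(\lambda)]$ on $G\times G$ is invariant under diagonal left translation. In the coordinates $(x,x^{-1}\lambda)$ it is Haar measure times a finite measure. By unimodularity, it gives the same mass to $U\times G$ and to $G\times U$. Hence
$$|U|(I-d_\pi)=\mathbb E\int_U(1-v)\,d\mu-d_\pi\,\mathbb E\int_U(1-u)\,dx. \tag{5}$$

If $\pi(\Lambda)g$ is a frame, then $u\equiv1$ on the whole hull by continuity. So $I\ge d_\pi$. If equality held, (5) and invariance would give $v=1$ at all points of almost every $\mu$. Then $T_\mu$ would be bijective, contradicting Theorem 2.

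If $\pi(\Lambda)g$ is a Riesz sequence, then $v=1$ at all points of every $\mu$ by continuity. So $I\le d_\pi$. Equality would force $u(\mu,\cdot)\equiv1$ almost surely, with the same contradiction.

For a lattice, apply this to the law of $x\Lambda$ with $x$ uniform in $G/\Lambda$. Its intensity is $1/\operatorname{vol}(G/\Lambda)$.

For amenable $G$, the densities are defined using a strong Følner sequence $(F_n)$. This means that $|F_nK\cap F_n^cK|/|F_n|\to0$ for every compact $K$. Then
$$D^-(\Lambda)=\liminf_n\inf_x\frac{\#(\Lambda\cap xF_n)}{|F_n|},\qquad D^+(\Lambda)=\limsup_n\sup_x\frac{\#(\Lambda\cap xF_n)}{|F_n|}.$$
Choose sets $x_nF_n$ that realize either density along a subsequence. Take the law of $y^{-1}\Lambda$ with $y$ uniform in $x_nF_n$. By the Følner property, every weak limit of these laws is invariant.

Let $\eta\in C_c(G)$ have integral one, and let $K=\operatorname{supp}\eta\cup\{e\}$. Then $\int_{x_nF_n}\eta(y^{-1}\lambda)\,dy=1_{x_nF_n}(\lambda)$ unless $\lambda\in x_n(F_nK\cap F_n^cK)$. By relative separation there are $o(|F_n|)$ such exceptions. So the intensity of the limit equals the chosen density. ∎

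## 6. Shearlets and curvelets

### 6.1 Proof of Theorem 4

The group $H^T$ acts properly on $\Omega=\bigcup\Omega_j$. So if $\hat g,\hat h\in C_c^\infty(\Omega)$, then $\langle g,\pi(t,M)h\rangle$ has compact support in $M$ and decays rapidly in $t$. The bounds are uniform for $\hat g$ in a bounded subset of $C_c^\infty(\Omega)$, so these $g$ have a common envelope. The Calderón integral $\int_H|\hat h(M^T\xi)|^2dM$ is constant on orbits. Choosing $h$ so that it equals one gives an analyzing window.

Now let $h$ be any analyzing window, and take $B=\mathbb R^d\rtimes H_0$. Then $A_B=C_0(\mathbb R^d)\rtimes H_0$. Each orbit map $\iota_j(M)=M^{-T}\xi_j$ embeds $C_0(H_0)\rtimes H_0\cong\mathcal K$ as an ideal of $A_B$. Let $e_j$ be the image of a fixed rank-one projection, and put $e=\sum e_j$.

Since $\Omega$ is conull, the sum of these $q$ ideals is weakly dense in the commutant of $\mathsf L$. So $\mathsf L$ has exactly $q$ classes of irreducible subrepresentations, namely the ranges of the $e_j$. The representation $\pi|_B$ is a sum of $q$ inequivalent irreducibles, one for each orbit, and it embeds in $\mathsf L\otimes1$. Hence the ranges of $P$ and $e$ carry equivalent representations.

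View $e$ in a corner of $A_B\otimes\mathcal K$. The space $P(A_B\otimes\mathcal K)e$ is weakly dense in the finite-dimensional space of intertwiners, so it equals that space. It therefore contains a unitary intertwiner, and $[P]=\sum[e_j]$.

Apply (T) to $H_0$. It identifies $K_0(A_B)$ with $K_d(C_0(\mathbb R^d))=\mathbb Z$. By naturality, $[e_j]$ corresponds to the degree of the open embedding $\iota_j$, up to a sign independent of $j$. The differential of $\iota_j$ at the identity is $X\mapsto-X^T\xi_j$. Any two isomorphisms $K_0(A_B)\to\mathbb Z$ agree up to sign, so the formula follows.

For the shearlet group the orbits are $\{\xi_1>0\}$ and its negative. The determinant is homogeneous of degree $d$ in $\xi$, so the index is $\pm(1+(-1)^d)$. This group has an analyzing window in $C_c^\infty(\mathbb R^d)$: by [FR], such a function with enough vanishing moments satisfies the amalgam condition. With this window, the generators in Theorem 1(c) also lie in $C_c^\infty(\mathbb R^d)$. ∎

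### 6.2 Proof of Theorem 5

Call $f$ a *test function* if $\hat f\in C_c^\infty(\{\xi_1\ne0\})$. Test functions are dense in $L^2(\mathbb R^2)$. We use one as analyzing window for the planar shearlet group.

**Full systems.** The periodization of $w$ over any lattice is bounded. Parseval's identity for Fourier series and Cauchy–Schwarz therefore give
$$\sum_m|\langle f,\psi_{j,k,m}\rangle|^2\lesssim C^2\int|\hat f(\xi)|^2\,\Psi(r^{-2j}\xi_1,\ r^{-j}\xi_2-kr^{-2j}\xi_1)\,d\xi. \tag{6}$$
Here $C$ is the constant in (1), and $\Psi(u,v)=\min(1,|u|)^{2\alpha}w(u,v)$. Moreover,
$$\sum_{k\in\mathbb Z}\Psi(u,v-ku)\lesssim\min(1,|u|)^{2\alpha}(1+|u|)^{-\gamma}(1+|u|^{-1}).$$
Since $2\alpha>1$, the sum of the right side over $u=r^{-2j}\xi_1$, $j\in\mathbb Z$, is uniformly bounded. So the synthesis operator of a full system has norm $O(C)$.

Decrease $\alpha$ and $\gamma$ slightly. Then $\hat\psi/(\min(1,|\xi_1|)^\alpha w)$ belongs to $C_0(\{\xi_1\ne0\})$. Hence there are test functions $\psi'$ such that $\psi-\psi'$ satisfies (1) with arbitrarily small $C$.

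If a full system were a Riesz basis, it would therefore remain one after replacing its generators by suitable test functions. The result would be a localized Riesz basis for the shearlet group, contradicting Theorem 4.

**Cone-adapted systems.** Suppose a cone-adapted system is a Riesz basis. Let $\mathcal F$ be the full system containing its first part, and let $\delta f(x)=r^{3/2}f(r^2x_1,rx_2)$. Then $\delta^{-J}\psi_{j,k,m}=\psi_{j-J,k,m}$. Since $k_j\to\infty$, each finite subfamily of $\mathcal F$ lies in the image of the first part under $\delta^{-J}$ for large $J$. So $\mathcal F$ is a Riesz sequence.

Let $f$ be a test function and $f_J=\delta^Jf$. On the support of $\hat f_J$ we have $|\xi_1|\asymp r^{2J}$ and $|\xi_2|\lesssim r^J$. We show that the other two parts contribute $o(1)$ to the frame sum of $f_J$.

For the second part, use (6) with the variables interchanged. For large $J$, the arguments of $\Psi$ satisfy $|u|\lesssim r^{J-2j}$ and $|v|\gtrsim r^{2J-j}$. There are $O(r^j)$ shears at scale $j$. So the contribution is
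$$\lesssim\sum_{0\le j\le J}r^jr^{-\gamma(2J-j)}+\sum_{j>J}r^jr^{-2\alpha j}\lesssim r^{(1-\gamma)J}+r^{(1-2\alpha)J}\longrightarrow0 .$$

For the third part, note that $|\hat f_J|^2\lesssim r^{-3J}$, and each translate of its support contains $O(r^{3J})$ points of the dual lattice. So the periodization of $|\hat f_J|^2$ is bounded. Parseval and Cauchy–Schwarz give
$$\sum_m|\langle f_J,\phi(\cdot-m)\rangle|^2\lesssim\int_{\operatorname{supp}\hat f_J}|\hat\phi|^2\longrightarrow0 .$$

The contribution of the first part is at most the frame sum of $f$ over $\mathcal F$. So $\mathcal F$ satisfies a lower frame bound on test functions, and hence on all of $L^2$. It is thus a Riesz basis, which we have just excluded.

**Curvelets.** Suppose a curvelet system is a Riesz basis. Let $\mathcal G$ be the closure of $\{g_i\}$ in the topology of $C_c^\infty$ on the Fourier side. It is compact and does not contain $0$.

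Apply the unitary $\pi(0,A_\varepsilon^{-1})$ and let $\varepsilon\to0$. The Fourier supports of the low-frequency elements shrink to the origin. The other elements become $\pi(t,M)g$ with $g\in\mathcal G$ and
$$M=A_\varepsilon^{-1}R_\theta A_a=\begin{pmatrix}(a/\varepsilon)^2\cos\theta&-a\varepsilon^{-2}\sin\theta\\ a^2\varepsilon^{-1}\sin\theta&(a/\varepsilon)\cos\theta\end{pmatrix}.$$
These matrices stay in a compact subset of $GL_2(\mathbb R)$ exactly when $a\asymp\varepsilon$ and $\sin\theta=O(\varepsilon)$. All their limit points in $GL_2(\mathbb R)$ lie in the shearlet group $H$.

Let $\nu_\varepsilon$ be the counting measure of the parameters $(t,M,g)$. By the Bessel bound and compactness, for each compact $\mathcal M\subset GL_2(\mathbb R)$,
$$\sup_{\varepsilon,\,t_0}\ \nu_\varepsilon\big(\{|t-t_0|\le1\}\times\mathcal M\times\mathcal G\big)<\infty. \tag{7}$$
Along a subsequence, $\nu_\varepsilon$ converges vaguely to a counting measure $\nu$ on $\mathbb R^2\times H\times\mathcal G$. Every finite subfamily of the limit system is a limit of finite subfamilies of the rescaled bases. So the limit system is a Riesz sequence. It is localized, because its windows lie in $\mathcal G$.

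Let $f$ be a test function. If $\langle f,\pi(t,M)g\rangle\ne0$, then $A_\varepsilon^{-1}\xi=R_\theta A_a^{-1}\eta$ for some $\xi\in\operatorname{supp}\hat f$ and $\eta\in\operatorname{supp}\hat g$. Comparing lengths gives $a\asymp\varepsilon$, and comparing directions gives $\sin\theta=O(\varepsilon)$. So $M$ lies in a fixed compact set. There the coefficients decay rapidly in $t$, uniformly in $M$ and $g$.

By (7), the frame sums of $f$ converge to its frame sum for the limit system. The lower frame bound therefore passes to the limit. We obtain a localized Riesz basis for the planar shearlet group, contradicting Theorem 4. ∎
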